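\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Av}{Av}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Sing}{\mathfrak{S}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\title{Measure rigidity for the binary Goldbach problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
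\begin{abstract}
Hardy and Littlewood conjectured asymptotic formulas for the number of pairs of primes with a given sum or difference.

We show that the Generalized Riemann Hypothesis for Hecke $L$-functions implies their formula for twin primes, ordered by height, in every number field with at least three independent units. In such a field it also implies that every even integer $h$ of large norm is a sum of two primes of norm at most $(Nh)^{1+o(1)}$. Over $\mathbb{Z}$, we prove the Goldbach asymptotic for almost all numbers of the form $2^a3^b5^c7^d$. This last result needs the Riemann hypothesis only for Dirichlet $L$-functions, a proof of which has recently been announced.

The main step uses measure rigidity to show that the large values of an exponential sum over units are covered by major arcs far more often than chance would allow.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

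Hardy and Littlewood \cite{HL} predicted how often an integer is a sum of three primes, a sum of two primes, or a difference of two primes. The first prediction became a theorem of Vinogradov. Helfgott \cite{HTern} later showed that every odd $n\geq 7$ is a sum of three primes. His treatment of the major arcs \cite{HMaj} combines smooth weights, an explicit formula and a finite verification of the Generalized Riemann Hypothesis (GRH).

For two primes, even the whole of GRH has not sufficed in the circle method. The mean square of the exponential sum over the primes up to $X$ is $X\log X$, whereas the main term has size $X$. Under GRH one obtains Goldbach's conjecture with $O(X^{1/2+\epsilon})$ exceptions, as Hardy and Littlewood knew; see \cite{LL} for a recent result of this strength. Gou, Wang and Xu \cite{GWX} remove the exceptions by assuming a ratios conjecture as well.

One measure of progress is the thinness of the sequences along which the conjecture holds almost always. This is known for polynomial values (see \cite{ACPP}), and for sequences growing like $\exp((\log n)^{c})$ with $c<3/2$ \cite{BP}. Under GRH it is known for intervals of polylogarithmic length \cite{KPP}. We will treat sequences that are spread over the whole range and yet have only $(\log X)^{O(1)}$ terms up to $X$.

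Sequences this thin matter for another reason. The prime pair conjecture was extended to number fields by Gross and Smith \cite{GS}. Bounded gaps are known in that setting \cite{CHLPT}, and the analogue of the conjecture in $\mathbb{F}_q[t]$ is known for suitable $q$ \cite{SS}. In a number field, a statement about \emph{almost all} the differences $hu$, with $u$ a unit, is a statement about the \emph{single} difference $h$.

\subsection{Results}
Let $K$ be a number field of degree $d$, with ring of integers $\OO$ and unit rank $r$. Let $\varrho$ be the residue of $\zeta_K$ at $1$, and let $N$ be the absolute norm. An element of $\OO$ is \emph{prime} if it generates a non-zero prime ideal. It is \emph{even} if every prime ideal of norm $2$ divides it. For $h\neq 0$, set
\[\Sing(h)=\prod_{\pp\mid h}\Big(1-\frac1{N\pp}\Big)^{-1}\prod_{\pp\nmid h}\Big(1-\frac2{N\pp}\Big)\Big(1-\frac1{N\pp}\Big)^{-2}.\]
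If $h$ is even, then $\Sing(h)\asymp Nh/\varphi(h)$. The \emph{height} of $\tau\in\OO$ is $\Ht(\tau)=\prod_\sigma\max(1,|\sigma(\tau)|)$, where $\sigma$ runs over the embeddings of $K$ in $\mathbb{C}$. By \emph{GRH for $K$} we mean the Riemann hypothesis for the $L$-functions of all unitary Hecke characters of $K$.

\begin{thm}\label{thm:twin}
Let $r\geq 3$ and assume GRH for $K$. Let $h\in\OO$ be even and non-zero. Then, as $X\to\infty$,
\[\#\{\tau:\Ht(\tau)\leq X,\ \tau\text{ and }\tau+h\text{ prime}\}\sim\frac{\Sing(h)}{(\varrho\log X)^2}\,\#\{\tau:\Ht(\tau)\leq X\},\]
where $\tau$ runs over $\OO$.
\end{thm}

This is the Hardy--Littlewood formula, and $h=2$ gives twin primes. The condition $r\geq3$ holds for every field of degree at least $7$ and for every totally real field of degree at least $4$.

Since $-\tau$ is prime whenever $\tau$ is, it follows that every even $h$ is a sum of two primes. In Goldbach's problem, however, the summands should not be much larger than their sum. This too can be arranged.

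\begin{thm}\label{thm:gold}
Let $r\geq3$ and $\epsilon>0$, and assume GRH for $K$. Every even $h\in\OO$ of large enough norm is a sum of two primes of norm at most
\[Nh\cdot\exp\big((\log Nh)^{2/r+\epsilon}\big).\]
\end{thm}

Over $\mathbb{Z}$, products of a few fixed primes can take the place of the units.

\begin{thm}\label{thm:smooth}
Assume GRH for Dirichlet $L$-functions. Let $\PP$ be a finite set of at least four primes, with $2\in\PP$. Then
\[\sum_{p+p'=n}\log p\,\log p'=(1+o(1))\,\Sing(n)\,n\]
as $n\to\infty$ along a subset of relative density $1$ of the integers whose prime factors all lie in $\PP$.
\end{thm}

A proof of GRH for Dirichlet $L$-functions has been announced by Alp\"oge \cite{Alp} and written out by Liu \cite[Thm.~1.1]{Liu}. Granting that work, Theorem \ref{thm:smooth} is unconditional. The extensions to number fields in \cite{LiuERH} and \cite{ERH} concern characters of finite order. We need characters of infinite order as well, so Theorems \ref{thm:twin} and \ref{thm:gold} remain conditional.

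All three theorems come from one estimate. Let $V=K\otimes\mathbb{R}$, and write $|x|$ for the largest absolute value of a coordinate of $x\in V$. Put $\vartheta(\xi)=\log N\xi$ if $\xi$ is prime, and $\vartheta(\xi)=0$ otherwise. We consider two kinds of sets $\UU$.
\begin{itemize}
\item[(U)] $\UU$ is the set of units $u$ with $|u|\leq Z$. We put $r'=r$.
\item[(S)] $K=\mathbb{Q}$, and $\UU$ is the set of integers in $(Z,2Z]$ whose prime factors lie in a fixed finite set $\PP$. We put $r'=|\PP|-1$.
\end{itemize}

\begin{thm}\label{thm:main}
Assume GRH for $K$. Fix $\epsilon_0>0$ and real functions $\eta_1,\eta_2\in C_c^\infty(V^\times)$. Let $X=Y^d\to\infty$. Let $Z>1$ and $h\in\OO\setminus\{0\}$ vary with $X$, subject to
\begin{equation}\label{eq:hyp}
|h|Z\ll Y,\qquad(\log Z)^{r'}\geq(\log X)^{2+\epsilon_0}.
\end{equation}
Then, in both cases (U) and (S),
\[\frac1{|\UU|}\sum_{u\in\UU}\bigg|\sum_{\xi\in\OO}\Big(\vartheta(\xi)\vartheta(\xi+hu)-\frac{\Sing(hu)}{\varrho^2}\Big)\eta_1\Big(\frac\xi Y\Big)\eta_2\Big(\frac{\xi+hu}Y\Big)\bigg|=o\Big(\frac{Nh}{\varphi(h)}X\Big).\]
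\end{thm}

The conditions \eqref{eq:hyp} force $r'\geq3$. Thus we prove nothing for fields of unit rank at most $2$, nor for an individual sum or difference in $\mathbb{Z}$. (A recent preprint \cite{TP} is devoted to twin primes in $\mathbb{Z}$; we have not examined it and do not use it.) The proof passes through a compactness argument and gives no rate of convergence.

\subsection{Main ideas}
Write $L=\log X$. We must estimate an integral of the shape
\[\int|S(\alpha)|^2m(\alpha)\,d\alpha,\]
where $S$ is a smoothed exponential sum over primes and $m$ is a normalized exponential sum over $h\UU$. The same shape occurs in Linnik's problem on two primes and powers of $2$ (\cite{Lin}, \cite{Gal}). There one uses many powers of $2$, and obtains a lower bound. We have a single factor $m$, and we want an asymptotic formula. There are two tasks.

The first is to show that the set where $|m(\alpha)|\geq\delta$ carries almost none of the mass of $|S|^2$, once the usual major arcs are removed. This set can have measure $X^{-c}$ with $c$ tiny, so pointwise bounds on $S$ are of no use. What GRH does give, much as in \cite{Sel} and \cite{KPP}, is a bound for the mass on the set $\|q\alpha\|\leq 1/H$. It holds even for very large $q$, and it is sharp up to a power of $L$.

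We will construct a \emph{random} modulus $q$ such that, whenever $|m(\alpha)|\geq\delta$, the event $\|q\alpha\|\ll 1/H$ is $L^A$ times likelier than one would expect. Here $A$ is as large as we wish. This is Theorem \ref{thm:rec}, the main new ingredient. The modulus is a sum of boundedly many elements of $\pm h\UU$, suitably rescaled.

The reason why this works is the principle behind Rudolph's theorem \cite{Rud}: a measure invariant under two independent multiplications is made up of Haar measure and a part of zero entropy. In case (U) we quote a theorem of Einsiedler and Lindenstrauss \cite{EL}. In case (S) there is no group acting, and we adapt the method of Host \cite{Host}; see also \cite{BLMV}.

The second task is to discard the set where $|m(\alpha)|<\delta$. The trivial bound for its contribution is $\delta XL$, which is too large by a factor of $L$. We remove this factor by majorizing the primes with a sieve weight. The idea comes from the transference principle of Green and Tao \cite{GT08}; we are closest to the forms it takes in \cite{CFZ} and, for short shifts, in \cite{TZ}. We need only one inequality (Proposition \ref{prop:sieve}). We prove it by counting closed walks, and this count is the source of the exponent $2$ in \eqref{eq:hyp}.

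\section{Preliminaries}

\subsection{Notation}
We have $V=\prod_vK_v$, where $v$ runs over the infinite places. Write $d_v=[K_v:\mathbb{R}]$ and $Nx=\prod_v|x|_v^{d_v}$. Let $\ee(x)=e^{2\pi i\Tr x}$, let $\OO^*$ be the inverse different, and let $\TT=V/\OO^*$. We write $\|\alpha\|$ for the distance from $\alpha$ to $\OO^*$, and $\|y\|_{\mathbb{Z}}$ for the distance from a real number $y$ to $\mathbb{Z}$.

We normalize $dx$ so that $\OO$ has covolume $1$, and $d\alpha$, $d\beta$ so that $\OO^*$ has covolume $1$. The subgroup of $\TT$ killed by an ideal $\qq$ is $\TT[\qq]$; it is dual to $\OO/\qq$. The annihilator of a torsion point $a\in\TT$ is $\qq_a$.

We keep the hypotheses of Theorem \ref{thm:main}, and write $L=\log X$. The symbol $\E_u$ is the average over $u\in\UU$. Implied constants may depend on $K$, $\PP$, $\epsilon_0$, the smooth weights and the constant in \eqref{eq:hyp}. The letter $c$ denotes a positive constant that may change from line to line.

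\subsection{The sets of shifts}\label{subs:shifts}
Let $\Gamma$ be $\OO^\times$ in case (U), and the group generated by $\PP$ in case (S). Fix a basis of $\Gamma$ modulo torsion, so that each element has an exponent vector.

In case (U), the exponent vectors of $\UU$ are the lattice points of a simplex of side $\asymp\log Z$. In case (S), they fill a slab of bounded thickness along a face of such a simplex. Moreover, in case (S), the numbers $\log(u/Z)$ become equidistributed in $(0,\log2]$, by Weyl's theorem. In both cases $|\UU|\asymp(\log Z)^{r'}$. Counting lattice points gives the following facts.
\begin{enumerate}
\item[(a)] Let $\gamma\in\Gamma$ have an exponent vector of length $o(\log Z)$. The proportion of $u\in\UU$ with $\gamma u\notin\UU$ is $o(1)$ in case (U), and $O(|\log\gamma|)+o(1)$ in case (S).
\item[(b)] Let $|\cdot|_*$ be an archimedean absolute value in case (U), and a $p$-adic one with $p\in\PP$ in case (S). For every $y$, the proportion of $u$ with $y\leq|u|_*\leq Cy$ is $O_C(1/\log Z)$.
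\item[(c)] If the exponent vectors of a subset of $\UU$ are pairwise equal or at least $\ell$ apart, the subset has density $O(1/\ell+1/\log Z)$.
\end{enumerate}
Note that $\log L=o(\log Z)$, by \eqref{eq:hyp}. We will also use the fact that two multiplicatively independent integers generate a \emph{non-lacunary} semigroup, meaning that the ratios of consecutive elements tend to $1$ \cite{Fur}.

\subsection{Hecke characters and Mellin transforms}
Let $\chi$ be a character of $(\OO/\qq)^\times$. Let $\Psi(\chi)$ be the set of unitary Hecke characters $\psi$ modulo $\qq$ such that $\psi((\xi))=\chi(\xi)\psi_\infty(\xi)$, where
\[\psi_\infty(x)=\prod_v(x_v/|x|_v)^{k_v}|x|_v^{it_v},\]
with $k_v\in\{0,1\}$ at the real places. Put $|\psi|_v=|k_v|+|t_v|$.

The $\psi_\infty$ that occur form a coset of the dual group of $V^\times/\OO^\times$, and the number of $\psi$ above each is the class number. Let $d\psi$ be the Haar measure dual to $dx/Nx$, divided by the class number. If all $B_v\geq1$, the set of $\psi\in\Psi(\chi)$ with $|\psi|_v\leq B_v$ for all $v$ has measure $O(\prod_vB_v^{d_v})$.

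Let $G$ be smooth and supported in $Y$ times a fixed compact subset of $V^\times$. Its Mellin transform is $\widetilde G(\psi)=\int G\,\overline{\psi_\infty}\,dx/Nx$. Fix $W\in C_c^\infty(0,\infty)$ with $W(Nx/X)=1$ on the support of $G$. Fourier inversion and Plancherel's theorem, applied to $\sum_{u\in\OO^\times}\chi(u)G(ux)$, give
\begin{gather}
\sum_{\xi}\vartheta(\xi)\chi(\xi)G(\xi)=\int_{\Psi(\chi)}\widetilde G(\psi)D(\psi)\,d\psi,\label{eq:mellin}\\
\int_{\Psi(\chi)}|\widetilde G(\psi)|^2d\psi\ll\frac1X\int|G(x)|^2dx,\label{eq:planch}
\end{gather}
where $D(\psi)=\sum_\pp\psi(\pp)W(N\pp/X)\log N\pp$.

Under GRH, the explicit formula and the usual bound for the number of zeros in an interval of length $1$ \cite[Ch.~5]{IK} give
\begin{equation}\label{eq:grh}
D(\psi)=D_0(\psi)+O\Big(X^{1/2}\log\Big(X\,N\qq\prod_v(2+|\psi|_v)\Big)\Big).
\end{equation}
Here $D_0(\psi)=\int y^{it}W(y/X)\,dy$ if $\psi=N^{it}$, and $D_0(\psi)=0$ otherwise.

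\section{Large values of exponential sums over units}

This section involves neither primes nor GRH. Given real numbers $c_u\in[-1,1]$, set
\[m(\alpha)=\E_u\,c_u\,\ee(hu\alpha),\qquad m_0(\beta)=\E_u\,\ee(u\beta).\]

\begin{thm}\label{thm:rec}
Fix $\delta\in(0,1)$ and $A>0$. For $X$ large there are a number $H$ with $1\leq H\leq L^{O_{\delta,A}(1)}$ and a random element $q$ of $\OO$ such that
\[|q|H\leq YL^2,\qquad\Prob(q=0)\leq H^{-d},\]
and such that, for every $\alpha\in\TT$ with $|m(\alpha)|\geq\delta$,
\[\Prob(\|q\alpha\|\leq2/H)\geq L^AH^{-d}.\]
\end{thm}

For any fixed $q\neq0$, the set of $\alpha$ with $\|q\alpha\|\leq2/H$ has measure $O(H^{-d})$. The gain is thus the factor $L^A$.

\subsection{Why should such moduli exist?}
If $m_0(\beta)$ is large, the points $u\beta$ are not equidistributed. Rigidity then says that a positive proportion of them have very few possible strings of digits. For two points with the same string, many digits of $(u-u')\beta$ vanish. This suggests taking $q=h(u-u')$.

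That choice allows only $H\leq L^{O(1)}$ with a fixed exponent, since otherwise the event $u=u'$ dominates. We therefore add $t$ such differences. Matching the digits then costs $t$ times as much, but zero entropy makes the cost negligible for every fixed $t$.

\subsection{A covering lemma}
In case (U), choose a torsion-free subgroup $U$ of finite index in $\OO^\times$ for which the field $F=\mathbb{Q}(U)$ has the least possible degree. Choose $\upsilon\in U$ with $|\upsilon|\geq3$. In case (S), let $\upsilon=p$ be a prime in $\PP$. For even $s$, put
\[J_s=\begin{cases}\{1,\upsilon,\dots,\upsilon^{s-1}\}&\text{in case (U)},\\ \{p^{-2},p^{-4},\dots,p^{-s}\}&\text{in case (S)}.\end{cases}\]
Given $\beta\in V$ and an integer $t\geq1$, call a subset of $\UU$ an \emph{$s$-cell} if any two of its elements $u,u'$ satisfy
\[\|\Tr(\gamma(u-u')\beta)\|_{\mathbb{Z}}\leq\frac1{6t}\qquad\text{for all }\gamma\in J_s.\]

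\begin{lem}\label{lem:cover}
Fix $t$ and $\delta,\theta\in(0,1)$. Take a sequence $X\to\infty$ and points $\beta=\beta(X)$ with $|m_0(\beta)|\geq\delta$. There is an even $s\geq1/\theta$ such that, for infinitely many $X$ in the sequence, some family of at most $e^{\theta s}$ $s$-cells covers at least $\delta|\UU|/6$ elements of $\UU$.
\end{lem}

\begin{proof}[Proof in case (U)]
We use the following result \cite[Thm.~1.1]{EL}. Let $\mathbb{Z}^r$ act on a torus by automorphisms. Assume that the action is not virtually cyclic, and that no subgroup of finite index preserves a proper infinite closed subgroup. Then an ergodic invariant probability measure is either Haar measure or has zero entropy for every element of $\mathbb{Z}^r$.

Let $\TT_F$ be the analogue of $\TT$ for $F$. The group $U\cong\mathbb{Z}^r$ acts faithfully on it, and $r\geq 2$. Every subgroup of finite index in $U$ generates $F$, so it preserves no proper infinite closed subgroup of $\TT_F$. The result therefore applies.

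Pass to a subsequence along which the distribution of $\Tr_{K/F}(u\beta)\in\TT_F$ converges weakly to a measure $\lambda$. By \S\ref{subs:shifts}(a), $\lambda$ is invariant under $U$. It has a non-trivial Fourier coefficient of modulus at least $\delta$. By the ergodic decomposition, $\lambda\geq\delta\lambda_0$ for some invariant probability measure $\lambda_0$ under which $\upsilon$ has zero entropy.

Cut $\mathbb{R}/\mathbb{Z}$ into $12t$ equal arcs. Partition $\TT_F$ according to the arcs that contain $\Tr_{F/\mathbb{Q}}(\upsilon^jx)$ for $0\leq j<s$. This partition has entropy $o(s)$ under $\lambda_0$. By Markov's inequality, for $s$ large, at most $e^{\theta s}$ atoms carry half of $\lambda_0$.

Doubling the arcs, we enclose each of these atoms in an open set whose preimage in $\UU$ is an $s$-cell. The union of the open sets has $\lambda$-measure at least $\delta/2$. The lemma follows by weak convergence.
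\end{proof}

\begin{proof}[Proof in case (S)]
Let $\epsilon>0$ be small in terms of $\delta$ and $\theta$. Write $\Gamma_\sigma=\{\gamma\in\Gamma:|\log\gamma|<\sigma\}$.

\emph{Averaging.} For a finitely supported probability measure $\lambda$ on $\Gamma$, put $F_\lambda(u)=\sum_\gamma\lambda(\gamma)\ee(\gamma u\beta)$. By a diagonal argument, we may assume that $\mathcal{N}(\lambda)=\lim\E_u|F_\lambda(u)|^2$ exists for every $\lambda$.

Let $\mathcal{N}_\sigma$ be the infimum of $\mathcal{N}(\lambda)$ over $\lambda$ supported in $\Gamma_\sigma$. It is bounded and monotone in $\sigma$. Hence we can choose $\sigma<\epsilon^2$ and $\lambda$ supported in $\Gamma_\sigma$ such that $\mathcal{N}(\lambda)\leq\mathcal{N}_{2\sigma}+\epsilon^2$.

Let $\lambda'$ be any finitely supported probability measure on $\Gamma_\sigma$. By \S\ref{subs:shifts}(a) and convexity, $\mathcal{N}(\lambda*\lambda')\leq\mathcal{N}(\lambda)+O(\sigma)$. The mean of $\lambda$ and $\lambda*\lambda'$ is supported in $\Gamma_{2\sigma}$. The parallelogram law now gives
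\begin{equation}\label{eq:par}
\E_u|F_\lambda(u)-F_{\lambda*\lambda'}(u)|^2\ll\epsilon^2
\end{equation}
for large $X$. Also $|\E_uF_\lambda|\geq\delta-O(\sigma)$. Thus $\mathcal{B}=\{u:|F_\lambda(u)|\geq\delta/2\}$ has density at least $\delta/3$.

\emph{Digits.} Take another prime of $\PP$. A suitable power of it generates a dense subgroup of $1+p^{b_0}\mathbb{Z}_p$ for some $b_0\geq1$. Let $Q=p^{2b}$, where $b\geq b_0$ is so large that $Q\geq6t$, that $Q^\epsilon\geq2\epsilon^{-2}$, and that $|v_p(\gamma)|\leq b$ on the support of $\lambda$.

For $j\geq0$, let $\mathcal{C}_j$ be the partition of $\UU$ according to $\lfloor Qu\beta\rfloor$ modulo $Q^{j+1}$. If $u$ and $u'$ lie in the same class of $\mathcal{C}_j$, then
\begin{equation}\label{eq:digit}
|(u-u')\beta-aQ^j|<1/Q
\end{equation}
for an integer $a$, which is divisible by $Q$ exactly when they lie in the same class of $\mathcal{C}_{j+1}$. In particular, the classes of $\mathcal{C}_j$ are $2bj$-cells. Call $u$ \emph{$j$-light} if its class in $\mathcal{C}_{j+1}$ is at most $\epsilon^2$ times as large as its class in $\mathcal{C}_j$.

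\emph{Light elements cancel.} Let $D$ be the prime-to-$p$ part of the least common denominator of the support of $\lambda$. For $j\geq j_0$, say, each class of $1+p^{b_0}\mathbb{Z}$ modulo $Q^3$ contains an integer $z\in\Gamma$ with $Dz/Q^{j+2}\in\Gamma_\sigma$. Indeed, the class contains some integer in $\Gamma$, and the integers in $\Gamma$ that are $1$ modulo $Q^3$ form a non-lacunary semigroup. Choose one such $z$ in each class, and let $\lambda'$ be uniform on the numbers $\gamma'=Dz/Q^{j+2}$.

Suppose that \eqref{eq:digit} holds with $Q\nmid a$, and that $\lambda(\gamma)>0$. Then
\[\gamma\gamma'(u-u')\beta=z\cdot\frac{\gamma Da}{Q^2}+O(1/Q).\]
The denominator of $\gamma Da/Q^2$ is $p^k$ with $b<k\leq6b$. Hence the average of $\ee(\gamma\gamma'(u-u')\beta)$ over $\gamma'$ is $O(1/Q)$.

Let $\mathcal{L}$ be the set of $j$-light elements in a class $C$ of $\mathcal{C}_j$. By duality and Cauchy--Schwarz,
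\[\Big(\sum_{u\in\mathcal{L}}|\E_{\gamma'}\ee(\gamma\gamma'u\beta)|\Big)^2\leq\sum_{u,u'\in\mathcal{L}}|\E_{\gamma'}\ee(\gamma\gamma'(u-u')\beta)|\ll\epsilon^2|C|^2.\]
We take square roots, sum over $C$, average over $\gamma$ and apply \eqref{eq:par}. The sum of $|F_\lambda(u)|$ over all $j$-light $u$ is then $O(\epsilon|\UU|)$. So the proportion of $\mathcal{B}$ that is $j$-light is $O(\epsilon/\delta^2)$.

\emph{Counting.} Fix $j_1\geq(j_0+1)/\epsilon$. By Markov's inequality, half of the elements of $\mathcal{B}$ are $j$-light for only $O(\epsilon j_1/\delta^2)$ indices $j<j_1$. A class of $\mathcal{C}_j$ splits into at most $Q$ classes, of which at most $\epsilon^{-2}$ are not light. These elements therefore lie in at most
\[Q\cdot(2\epsilon^{-2})^{j_1}Q^{O(\epsilon j_1/\delta^2)}=Q^{O(\epsilon j_1/\delta^2)}\]
classes of $\mathcal{C}_{j_1}$. We take $s=2bj_1$.
\end{proof}

\subsection{From one block of digits to many}
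Fix $A'>0$, and put
\[n=\lfloor A'\log L\rfloor,\qquad H=n|\upsilon|^n.\]
In case (U), let $\VV=\UU'=\{u\in\UU:|u|\leq Z/|\upsilon|^n\}$. In case (S), let $\UU'=\{u\in\UU:p^n\mid u\}$ and $\VV=p^{-n}\UU'$. In both cases $\VV\subset\OO$, $|\UU'|\sim|\UU|$, and $|y|H\leq2nZ$ for all $y\in\VV$.

A set $J\subset\OO$ is \emph{dissociated} if the linear combinations of its elements with coefficients in $\{0,\pm1\}$ are all distinct.

\begin{lem}\label{lem:many}
Fix $\delta$, $A'$ and $t$, and let $X$ be large. If $|m_0(\beta)|\geq\delta$, there are a dissociated set $J\subset\OO$ and a set $\GG\subset\VV$ with
\[\sum_{\gamma\in J}|\gamma|\leq H,\qquad|J|\geq\frac{\delta n}{100},\qquad|\GG|\geq e^{-\delta n/(2000t)}|\VV|,\]
such that $\|\Tr(\gamma(y-y')\beta)\|_{\mathbb{Z}}\leq1/(6t)$ for all $\gamma\in J$ and $y,y'\in\GG$.
\end{lem}

\begin{proof}
Suppose that the conclusion fails along a sequence $X\to\infty$. Apply Lemma \ref{lem:cover} with $\theta$ small in terms of $\delta$ and $t$.

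For $0\leq i<\lfloor n/s\rfloor$ we define $\gamma_i\in\Gamma$. In case (U), put $\gamma_i=\upsilon^{is}$. In case (S), put $\gamma_i=z_i/p^{is}$, where $z_i\in\Gamma$ is an integer prime to $p$, chosen so that $|\log\gamma_i|$ is at most a small constant times $\delta$. Such $z_i$ exist by non-lacunarity, since $s\geq1/\theta$.

By \S\ref{subs:shifts}(a), for each $i$, the element $\gamma_iu$ lies in one of our cells for a proportion at least $\delta/10$ of the $u\in\UU'$. Hence a proportion at least $\delta/20$ of the $u$ have this property for a proportion at least $\delta/20$ of the $i$.

For each such $u$ and each $i$, record a cell containing $\gamma_iu$, or the fact that there is none. There are at most $(1+e^{\theta s})^{n/s}\leq e^{2\theta n}$ possible records. Let $\GG$ correspond to the most popular one. Then $|\GG|\geq(\delta/20)e^{-2\theta n}|\VV|$, which is enough.

Let $J$ be the union of the sets $\gamma_iJ_s$ in case (U), and of the sets $p^n\gamma_iJ_s$ in case (S), taken over the $i$ for which this record names a cell. Then $\delta n/100\leq|J|\leq n$, and the elements of $J$ are integers of size at most $|\upsilon|^n$.

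In case (U), $J$ is dissociated because $|\upsilon|\geq3$. In case (S), it is dissociated because the $p$-adic valuations of its elements differ by at least $2$. The last property holds by the definition of an $s$-cell. Thus the conclusion holds for infinitely many $X$ in the sequence, a contradiction.
\end{proof}

We must also know that a long sum of elements of $\VV$ is spread out.

\begin{lem}\label{lem:atom}
Let $y_1,\dots,y_t$ be independent and uniform in $\VV$. Then, for every $a$,
\[\Prob(y_1+\dots+y_t=a)\ll_t(\log Z)^{-\lfloor t/2\rfloor}.\]
\end{lem}

\begin{proof}
At the cost of a factor $t!$, we count only solutions with $|y_1|_*\geq\dots\geq|y_t|_*$. For each odd $i<t$, either $|y_{i+1}|_*\geq|y_i|_*/(2t)$, or $|y_i|_*$ is within a factor $2$ of $|a-y_1-\dots-y_{i-1}|_*$. Thus the size of one of $y_i$, $y_{i+1}$ is determined, up to a bounded factor, by the terms before it. Now apply \S\ref{subs:shifts}(b).
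\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:rec}]
Put $\delta'=\delta^2/2$. Suppose that $|m(\alpha_j)|\geq\delta$ for $1\leq j\leq k$, and that $|m_0(h(\alpha_i-\alpha_j))|<\delta'$ for $i\neq j$. Cauchy--Schwarz in $u$ gives $(k\delta)^2\leq k+k^2\delta'$, so $k\leq1/\delta'$.

Take a maximal such family. Every $\alpha$ with $|m(\alpha)|\geq\delta$ then satisfies
\begin{equation}\label{eq:near}
|m_0(\beta)|\geq\delta',\qquad\beta=h(\alpha-\alpha_j),
\end{equation}
for some $j$. We will build a random modulus for each $j$, and choose $j$ uniformly at the end.

Let $A'=400(A+1)/\delta'$; this fixes $n$, $H$ and $\VV$. Since $H\leq L^{O(1)}$ and $\log Z\geq L^{2/r'}$, we can fix $t$ such that $(\log Z)^{\lfloor t/2\rfloor}\geq H^{2d}L$.

Divide $\TT$ into $O(H^d)$ boxes of diameter at most $1/H$. Choose $(y_1,\dots,y_t)$ uniformly in $\VV^t$, and let $\Sigma$ be the sum of its entries. Then choose $(y_1',\dots,y_t')$ uniformly among the tuples whose sum $\Sigma'$ puts $h\Sigma'\alpha_j$ in the same box as $h\Sigma\alpha_j$. Given the box, the two tuples are independent and identically distributed. Set
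\[q=h(\Sigma-\Sigma').\]
Then $\|q\alpha_j\|\leq1/H$ and $|q|H\ll_tnY$. Moreover,
\[\Prob(q=0)\ll H^d\max_a\Prob(\Sigma=a),\]
which is $o(H^{-d})$ by Lemma \ref{lem:atom}.

Let $\alpha$ satisfy \eqref{eq:near}, and put $x=q(\alpha-\alpha_j)=(\Sigma-\Sigma')\beta$. By conditional independence, $\E\,\ee(\gamma x)\geq0$ for every $\gamma\in\OO$. Fix a Schwartz function $\phi\geq0$ on $V$ that is at least $1$ on the unit ball and whose Fourier transform is supported in the unit ball. Take $J$ and $\GG$ from Lemma \ref{lem:many}, with $\delta'$ in place of $\delta$. Then
\[H^d\,\Prob(\|x\|\leq1/H)\gg\E\sum_{\gamma\in\OO}\phi(\gamma/H)\ee(\gamma x)\geq\E\prod_{\gamma\in J}(1+\Re\,\ee(\gamma x)).\]
The first step is Poisson summation. The second holds because $J$ is dissociated: the product has Fourier coefficients in $[0,1]$, at frequencies of size at most $H$.

The product is non-negative. If all $2t$ entries lie in $\GG$, then $\|\Tr(\gamma x)\|_{\mathbb{Z}}\leq1/6$ for each $\gamma\in J$, and the product is at least $(3/2)^{|J|}$. By conditional independence and Cauchy--Schwarz, this happens with probability at least $(|\GG|/|\VV|)^{2t}$. Hence
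\[H^d\,\Prob(\|q\alpha\|\leq2/H)\gg e^{-\delta'n/1000}(3/2)^{\delta'n/100}\geq e^{\delta'n/400}\gg L^{A+1}.\]
The random choice of $j$ costs only a constant factor.
\end{proof}

\section{Explicit formulas and major arcs}

From now on we assume GRH for $K$. Let $\eta$ be $\eta_1$ or $\eta_2$, and put
\[S(\alpha)=\sum_\xi\vartheta(\xi)\eta(\xi/Y)\ee(\alpha\xi),\qquad M(\beta)=\frac1\varrho\int_V\eta(x/Y)\ee(\beta x)\,dx.\]
We have $\int_\TT|S|^2\ll XL^2$ and $\int_V|M|^2\ll X$. Also $M(\beta)\ll_AX(1+Y|\beta|)^{-A}$ for every $A$.

\subsection{A general mean square estimate}
\begin{lem}\label{lem:mean}
Let $N\qq\leq X^2$ and $1\leq B_v\leq X^{O(1)}$. Put $B=\prod_vB_v^{d_v}$, and let $\mathcal{R}$ be the box $\{\beta:|\beta|_v\leq B_v/Y\text{ for all }v\}$. Then
\[\sum_{a\in\TT[\qq]}\int_{\mathcal{R}}\Big|S(a+\beta)-\frac{\mu(\qq_a)}{\varphi(\qq_a)}M(\beta)\Big|^2d\beta\ll N\qq\cdot BL^3.\]
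\end{lem}

\begin{proof}
Only $O(1)$ terms of $S$ are not coprime to $\qq$, and we may discard them. Let $S_\chi$ be $S$ twisted by a character $\chi$ modulo $\qq$. Let $I_\chi$ be $1$ for the principal character and $0$ otherwise. By orthogonality, the left side becomes
\[\frac{N\qq}{\varphi(\qq)}\sum_\chi\int_{\mathcal{R}}|S_\chi(\beta)-I_\chi M(\beta)|^2d\beta.\]
It is enough to show that each integral is $O(BL^2)$.

By duality, this amounts to proving
\begin{equation}\label{eq:dual}
\sum_\xi\vartheta(\xi)\chi(\xi)G(\xi)-\frac{I_\chi}\varrho\int G(x)\,dx\ll B^{1/2}L
\end{equation}
for $G(x)=\eta(x/Y)\int_{\mathcal{R}}g(\beta)\ee(\beta x)\,d\beta$ with $\int|g|^2=1$.

An invariant derivative of $G$ in the direction of $K_v^\times$ costs a factor $O(B_v)$ in $L^2$ norm. Applying \eqref{eq:planch} to $G$ and its derivatives, we get
\[\int|\widetilde G(\psi)|^2\prod_v(1+|\psi|_v/B_v)^8\,d\psi\ll1/X.\]
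On the other hand, \eqref{eq:grh} gives
\[\int|D(\psi)-D_0(\psi)|^2\prod_v(1+|\psi|_v/B_v)^{-8}\,d\psi\ll XBL^2.\]

By Mellin inversion, the contribution of $D_0$ to \eqref{eq:mellin} is $I_\chi\int G$ times a constant depending only on $K$. The constant is $1/\varrho$, as one sees by repeating the computation with $1$ in place of $\vartheta$. Cauchy--Schwarz now gives \eqref{eq:dual}.
\end{proof}

Define the major arcs by
\[\MM=\{a+\beta:N\qq_a\leq X^{1/10},\ |\beta|\leq Y^{-9/10}\}.\]
These arcs are disjoint. Summing Lemma \ref{lem:mean} over $\qq$, we obtain
\begin{equation}\label{eq:major}
\int_\MM\Big|S(a+\beta)-\frac{\mu(\qq_a)}{\varphi(\qq_a)}M(\beta)\Big|^2\ll X^{3/10}L^3.
\end{equation}

\subsection{The mass on the set of large values}
\begin{prop}\label{prop:large}
Fix $\delta\in(0,1)$, and let $\mathfrak{A}=\{\alpha\in\TT\setminus\MM:|m(\alpha)|\geq\delta\}$. Then
\[\int_{\mathfrak{A}}|S(\alpha)|^2d\alpha=o(X).\]
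\end{prop}

\begin{proof}
Take $H$ and $q$ from Theorem \ref{thm:rec}, with $A=2d+4$. Consider first a fixed value $q\neq0$.

If $\|q\alpha\|\leq2/H$, then $\alpha=a+\beta$ with $a\in\TT[(q)]$ and $|\beta|_v\leq2/(H|q|_v)$. Apply Lemma \ref{lem:mean} with $B_v=2YL^2/(H|q|_v)\geq1$. The resulting bound is $O(XL^{2d+3}H^{-d})$.

If moreover $\alpha\notin\MM$, then either $M(\beta)$ is negligible or $N\qq_a>X^{1/10}$. By the divisor bound, the terms $\mu(\qq_a)M(\beta)/\varphi(\qq_a)$ then contribute $O(X^{19/20})$. Thus
\[\int_{\alpha\notin\MM,\ \|q\alpha\|\leq2/H}|S(\alpha)|^2d\alpha\ll XL^{2d+3}H^{-d}.\]

Now average over $q$, using the trivial bound when $q=0$. We get
\[L^AH^{-d}\int_{\mathfrak{A}}|S(\alpha)|^2d\alpha\ll XL^{2d+3}H^{-d}.\qedhere\]
\end{proof}

\section{A sieve inequality}\label{sec:sieve}

\subsection{Setup}
Let $w$ be a large fixed number. We will let $X\to\infty$ first and $w\to\infty$ afterwards. Implied constants do not depend on $w$, provided that $X$ is large in terms of $w$. Call a quantity \emph{small} if it is $O(w^{-c})+o(1)$. Multiplying by a power of $\log w$, or taking a root, preserves smallness.

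Let $\hh$ be the product of the primes $\pp\mid h$ with $N\pp\leq L/\log L$. Let $\ww$ be the product of these primes and of all other primes of norm at most $w$. Then $N\ww=X^{o(1)}$. Put
\[\kappa=N\hh/\varphi(\hh),\qquad\kappa'=N\ww/\varphi(\ww)\ll\kappa\log w.\]
By Mertens' theorem, any non-zero $\Delta\in\OO$ of norm $X^{O(1)}$ satisfies
\begin{equation}\label{eq:mert}
\sum_{\pp\mid\Delta,\ N\pp>L/\log L}\frac1{N\pp}=o(1).
\end{equation}
In particular, $\kappa\sim Nh/\varphi(h)$. For a large constant $C$, write
\[\Xi(\Delta)=\prod_{\pp\mid\Delta,\ \pp\nmid\ww}(1+C/N\pp).\]
Then $\Xi(\Delta)\ll(\log L)^C$.

For a function $g$ on $\OO$, set
\[\int g=\frac\kappa X\sum_{(\xi,\hh)=1}g(\xi).\]
We use this integral to define $\langle g,g'\rangle$ and $\|g\|_2$. All functions that we integrate will be supported in a ball $|\xi|\ll Y$. Fix a non-negative $\Omega\in C_c^\infty(V)$ with $\Omega(\xi/Y)\geq1$ on that ball. Let $\Av$ be the average over $\xi$ coprime to $\hh$, weighted by $\Omega(\xi/Y)$. Thus $\int|g|\ll\Av|g|$.

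Fix an integer $k>1+1/\epsilon_0$. Fix a smooth real function $\omega$ with $\omega(0)=1$ and $\omega(y)=0$ for $y\geq1/(20k)$. Our sieve weight is
\[\nu(\xi)=\frac{\varrho L}{\kappa'\int_0^\infty\omega'^2}\bigg(\sum_{\mathfrak{d}\mid\xi,\ (\mathfrak{d},\ww)=1}\mu(\mathfrak{d})\,\omega\Big(\frac{\log N\mathfrak{d}}L\Big)\bigg)^2.\]
Put $\varpi=1+\nu$. We need two estimates of a standard kind, which we prove in the appendices.

\begin{lem}\label{lem:corr}
Let $x_1,\dots,x_j\in\OO$, with $j\leq4k$ and $|x_i|\ll Y$, take $j'$ distinct values. Let $\Delta$ be the product of their non-zero differences. Then
\[\Av\prod_i\nu(\xi+x_i)\ll L^{j-j'}\Xi(\Delta).\]
If $j'=j$, the average is $1+O(\Xi(\Delta)-1+\Xi(\Delta)/w)+o(1)$.
\end{lem}

\begin{lem}\label{lem:rom}
Let $u_1,\dots,u_{2k}$ be independent and uniform in $\UU$. Let $\Delta$ be a product of boundedly many factors $h\sum_ie_iu_i$, in each of which the $e_i\in\{0,\pm1\}$ are not all zero. Then the expectation of $(\Xi(\Delta)-1)1_{\Delta\neq0}$ is small.
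\end{lem}

Define
\[Tg(\xi)=\E_u\,c_u\,g(\xi+hu),\qquad T_0g(\xi)=\tfrac12\E_u\big(g(\xi+hu)+g(\xi-hu)\big).\]
The shifts preserve coprimality to $\hh$, so the adjoint $T^*$ is obtained by replacing $h$ with $-h$.

Among four random shifts $\pm hu$, only $4-i$ are distinct with probability $O(|\UU|^{-i})$. The two lemmas therefore give
\begin{equation}\label{eq:four}
\Av\varpi\ll1,\qquad\Av(T_0\varpi)^4\ll1.
\end{equation}

\subsection{Counting closed walks}
\begin{prop}\label{prop:sieve}
Assume that the $c_u$ are supported on a set $\UU_1$ that contains no solution of $u+u'=u''$. Let $g$ be real and supported in $|\xi|\ll Y$. Suppose that either $|g|\leq\varpi$ or $|g|\leq T_0\varpi$. Then $\int(\nu-1)(Tg)^2$ is small. The same holds with $T^*$ in place of $T$.
\end{prop}

\begin{proof}
Let $x=hu$ and $y=hu'$. After a translation, the integral becomes
\[\int\E_{u,u'}\,(\nu-1)(\xi-x-y)\cdot c_ug(\xi-x)\cdot c_{u'}g(\xi-y).\]
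For each $\xi$, define a symmetric matrix indexed by $h\UU_1$:
\[M_\xi(x,y)=\frac1{|\UU|}\,\varpi(\xi-x)^{1/2}\,(\nu-1)(\xi-x-y)\,\varpi(\xi-y)^{1/2}.\]
The integrand is at most $2\|M_\xi\|_{\mathrm{op}}\,T_0(g^2/\varpi)(\xi)$ in absolute value. By \eqref{eq:four}, $\|T_0(g^2/\varpi)\|_2\ll1$ under either hypothesis on $g$. By H\"older's inequality, it is enough to show that $\Av\operatorname{tr}M_\xi^{2k}$ is small. This quantity equals
\begin{equation}\label{eq:trace}
\frac1{|\UU|^{2k}}\sum_{x_1,\dots,x_{2k}\in h\UU_1}\Av\prod_{i=1}^{2k}\varpi(\xi-x_i)\,(\nu-1)(\xi-x_i-x_{i+1}),
\end{equation}
with indices taken modulo $2k$.

Call the $x_i$ \emph{vertices} and the $x_i+x_{i+1}$ \emph{edges}. By the hypothesis on $\UU_1$, no vertex equals an edge.

Suppose first that all $4k$ values are distinct. We expand the product and apply Lemma \ref{lem:corr}. The main terms cancel. The errors have a small average, by Lemma \ref{lem:rom}.

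For any other tuple, let $j_1$ be the number of distinct vertices and $j_2$ the number of distinct edges. By Lemma \ref{lem:corr}, the tuple contributes
\[O\big(L^{4k-j_1-j_2}(\log L)^C\big).\]
Each coincidence among vertices or among edges is a linear relation. Let $R$ be the space of linear forms spanned by these relations, and let $\ell\geq1$ be its dimension. There are $O(1)$ possible spaces $R$. Each one vanishes on a proportion at most $|\UU|^{-\ell}$ of the tuples.

The space of all linear forms modulo $R$ has dimension $D=2k-\ell$. It is spanned by the vertices, and also by the edges together with one vertex. Hence $j_1\geq D$ and $j_2\geq D-1$. It follows that $4k-j_1-j_2\leq2\ell$, unless $j_1=D$ and $j_2=D-1$, in which case it is $2\ell+1$.

In that exceptional case, the distinct vertices form a basis. So two edges are equal only if they join the same pair of vertices. Our closed walk thus traces out a connected graph with $D$ vertices and $D-1$ edges, that is, a tree. It crosses every edge at least twice. Therefore $D-1\leq k$, or $\ell\geq k-1$.

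Since $|\UU|\gg L^{2+\epsilon_0}$, the tuples with coincidences contribute
\[O\big((\log L)^C(L^{-\epsilon_0}+L^{1-\epsilon_0(k-1)})\big)=o(1)\]
to \eqref{eq:trace}.
\end{proof}

\begin{cor}\label{cor:sieve}
Under the same hypotheses, let $f$ be supported in $|\xi|\ll Y$, with $|f|\leq\varpi$. Then $|\langle f,Tg\rangle|\ll\|Tg\|_2$ plus a small quantity. The same holds for $T^*$.
\end{cor}

\begin{proof}
By Cauchy--Schwarz and \eqref{eq:four},
\[\langle f,Tg\rangle^2\ll\int\varpi\,(Tg)^2=2\|Tg\|_2^2+\int(\nu-1)(Tg)^2.\qedhere\]
\end{proof}

\section{The main estimate and its consequences}

\subsection{Proof of Theorem \ref{thm:main}}
Split $\UU$ into residue classes modulo a fixed prime that divides none of its elements. No class contains a solution of $u+u'=u''$. It is enough to treat one class $\UU_1$. For $u\in\UU_1$, let $c_u$ be the sign of the inner sum in the theorem. For other $u$, let $c_u=0$.

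For $i=1,2$, put
\[f_i(\xi)=\frac{\vartheta(\xi)}\kappa\,\eta_i(\xi/Y),\qquad f_i^\sharp(\xi)=\frac{\kappa'\,1_{(\xi,\ww)=1}}{\kappa\varrho}\,\eta_i(\xi/Y),\qquad f_i^\flat=f_i-f_i^\sharp.\]
These functions are supported on elements coprime to $\hh$, and they are $O(\varpi\log w)$. We drop the index $i$ for the moment. The plan is to show that $T^*Tf^\flat$ is small, and then to use Corollary \ref{cor:sieve} twice.

\emph{First step: $\|T^*Tf^\flat\|_2$ is small.} Let $S^\sharp(\alpha)=\kappa\sum_\xi f^\sharp(\xi)\ee(\alpha\xi)$. By Parseval,
\begin{equation}\label{eq:pars}
\|T^*Tf^\flat\|_2^2=\frac1{\kappa X}\int_\TT|m|^4|S-S^\sharp|^2.
\end{equation}
By Poisson summation, up to $O(X^{-10})$, the sum $S^\sharp$ equals $\mu(\qq_a)M(\beta)/\varphi(\qq_a)$ on the major arcs with $\qq_a\mid\ww$, and it vanishes elsewhere.

Outside $\MM$, the points with $|m|\geq1/w$ contribute $o(1)$ to \eqref{eq:pars}, by Proposition \ref{prop:large}. The points with $|m|<1/w$ contribute at most $w^{-2}\|Tf^\flat\|_2^2$, which is small by \eqref{eq:four}.

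By \eqref{eq:major}, the contribution of $\MM$ is at most $o(1)$ plus a constant times
\begin{equation}\label{eq:tail}
\frac1\kappa\sup_\beta\sum_{\substack{\qq\nmid\ww\\N\qq\leq X}}\frac{\mu^2(\qq)}{\varphi(\qq)^2}\sum_{a:\,\qq_a=\qq}|m(a+\beta)|^2.
\end{equation}
Write $\qq=\qq_1\qq_2$, where $\qq_1\mid\ww$ and $\qq_2\neq(1)$ is coprime to $\ww$. For every $\alpha$, orthogonality gives
\[\sum_{a\in\TT[\qq_2]}|m(\alpha+a)|^2\leq N\qq_2\cdot\Prob\big(\qq_2\mid h(u-u')\big).\]
Also $\sum_{\qq_1\mid\ww}1/\varphi(\qq_1)=\kappa'$. Hence \eqref{eq:tail} is at most
\[\frac{\kappa'}\kappa\Big(\E_{u,u'}\big(\Xi(h(u-u'))-1\big)1_{u\neq u'}+O(L/|\UU|)\Big).\]
This is small by Lemma \ref{lem:rom}.

\emph{Second step: $\|Tf^\flat\|_2$ is small.} We have $\|Tf^\flat\|_2^2=\langle f^\flat,T^*g\rangle$ with $g=Tf^\flat$. Since $|g|\ll(\log w)T_0\varpi$, we can apply Corollary \ref{cor:sieve} and the first step. As $T$ is normal, $\|T^*f^\flat\|_2$ is small too.

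\emph{Third step.} We have
\[\langle f_1,Tf_2\rangle-\langle f_1^\sharp,Tf_2^\sharp\rangle=\langle f_1,Tf_2^\flat\rangle+\langle T^*f_1^\flat,f_2^\sharp\rangle.\]
The first term on the right is small by Corollary \ref{cor:sieve} and the second step. The other is small by Cauchy--Schwarz and the second step.

It remains to evaluate $\langle f_1^\sharp,Tf_2^\sharp\rangle$. The function $\kappa'^2\,1_{(\xi(\xi+hu),\ww)=1}$ is periodic modulo $\ww$, so Poisson summation lets us replace it by its mean. That mean is the part of the product $\Sing(hu)$ coming from $\pp\mid\ww$. By \eqref{eq:mert}, it differs from $\Sing(hu)$ by $\kappa$ times a small quantity.

We have shown that the contribution of $\UU_1$ to the left side in Theorem \ref{thm:main} is $\kappa X$ times a small quantity. That contribution does not depend on $w$. We let $w\to\infty$. \qed

\subsection{Twin primes}
We now prove Theorem \ref{thm:twin}. Here $h$ is fixed.

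Every $\tau$ with $\Ht(\tau)\ll X$ lies in a box $u^{-1}\{\xi:|\xi|\ll Y\}$, where $u$ is a unit with $|u|\ll Y$. There are $O(L^r)$ such boxes, each with $O(X)$ points. Each contains $O(X/L^2)$ points with $\tau$ and $\tau+h$ prime. This follows from Lemma \ref{lem:corr} with $j=2$, since primes of norm at most $X^{1/2}$ contribute only $O(X^{1/2}L^r)$.

If $|\tau|_v\leq L$ for some $v$, we can choose $u$ with $|u|_v\gg Y/L$. There are only $O(L^{r-1}\log L)$ such units. So we may restrict both sides of the theorem to the set $\mathcal{T}$ of $\tau$ with $|\tau|_v>L$ for all $v$. On $\mathcal{T}$ we have $\Ht(\tau)=N\tau\sim N(\tau+h)$.

Let $W_1\in C_c^\infty(0,\infty)$. By a partition of unity, choose $\eta_1$ such that $\sum_{u\in\OO^\times}\eta_1(ux)=W_1(Nx)$. Let $\eta_2=1$ near the support of $\eta_1$. Apply Theorem \ref{thm:main} with $Z=Y/\sqrt L$, drop the absolute values, and substitute $\xi=u\tau$.

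Each $\tau$ then receives the weight $\sum_{u\in\UU}\eta_1(u\tau/Y)$. This weight is bounded, vanishes unless $\Ht(\tau)\ll X$, and equals $W_1(N\tau/X)$ on $\mathcal{T}$. Therefore
\[\sum_{\tau\in\mathcal{T}}\Big(\vartheta(\tau)\vartheta(\tau+h)-\frac{\Sing(h)}{\varrho^2}\Big)W_1(N\tau/X)=o(XL^r).\]
The same substitution shows that
\[\sum_{\tau\in\mathcal{T}}W_1(N\tau/X)=\Big(c_K\int W_1+o(1)\Big)XL^r,\]
where $c_K>0$ depends only on $K$.

Now approximate the indicator function of $[\epsilon,1]$ from above and below by functions $W_1$. By the upper bounds above, the range $\Ht(\tau)\leq\epsilon X$ changes either side of the theorem by $O(\epsilon XL^{r-2})$. Letting $\epsilon\to0$, we obtain Theorem \ref{thm:twin}.

\subsection{Sums of two primes}
For Theorem \ref{thm:gold}, we may assume that $\epsilon<1/3$. After multiplying $h$ by a unit, we may also assume that $|h|\asymp(Nh)^{1/d}$. Put
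\[Z=\exp\big((\log Nh)^{2/r+\epsilon/2}\big),\qquad Y=|h|Z^2.\]
Then $L\sim\log Nh$, and \eqref{eq:hyp} holds.

Take $\eta_1=\eta_2\neq0$. For every $u$, the main term in Theorem \ref{thm:main} is $\gg X\,Nh/\varphi(h)$. Hence there are a unit $u$ and primes $\xi$, $\xi+hu$ of norm $O(X)=O(Nh\cdot Z^{2d})$. The required representation is
\[h=u^{-1}(\xi+hu)+(-u^{-1}\xi).\]

For Theorem \ref{thm:smooth}, use case (S) with $h=2$ and $X=Y=Z$. Let $\eta_2$ take values in $[0,1]$, be supported in $(0,5)$ and equal $1$ on $[\epsilon,4]$. Let $\eta_1(x)=\eta_2(-x)$. The sum in Theorem \ref{thm:main} then counts the representations $2u=p+p'$, with full weight when $p,p'\geq\epsilon Z$.

By the upper bound sieve \cite[Ch.~3]{MV}, the remaining representations contribute $O(\epsilon Z)$. Letting $\epsilon\to0$, we get
\[\E_u\Big|\sum_{p+p'=2u}\log p\,\log p'-\Sing(2u)\,2u\Big|=o(Z).\]
Almost all integers with prime factors in $\PP$ are even. Theorem \ref{thm:smooth} now follows from Markov's inequality and a sum over dyadic ranges.

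\appendix

\section{Correlations of the sieve weight}

We prove Lemma \ref{lem:corr}, following the form of the Goldston--Y{\i}ld{\i}r{\i}m computation given in \cite[App.~D]{GT10}.

Expand the $j$ squares. For given ideals $\mathfrak{d}_i,\mathfrak{d}_i'$, the conditions $\mathfrak{d}_i,\mathfrak{d}_i'\mid\xi+x_i$ define either the empty set or one residue class modulo an ideal $\mathfrak{l}$. Here $\mathfrak{l}$ is coprime to $\ww$, and $N\mathfrak{l}\leq X^{2/5}$. By Poisson summation, such a class has weight $1/N\mathfrak{l}+O(X^{-10})$ under $\Av$.

For $y\geq0$, write $\omega(y)=\int\omega^*(t)e^{-(1+it)y}\,dt$, with $\omega^*$ rapidly decreasing. Attach a variable $z=(1+it)/L$ to each of the $2j$ divisors, and call these variables $z_i$, $z_i'$. Up to a negligible error, our average is
\[\bigg(\frac{\varrho L}{\kappa'\int_0^\infty\omega'^2}\bigg)^j\int\prod_{\pp\nmid\ww}E_\pp\prod_i\omega^*(t_i)\omega^*(t_i')\,dt_i\,dt_i',\]
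where
\[E_\pp=1+\frac1{N\pp}\sum_{a\bmod\pp}\Big(\prod_{i:\,x_i\equiv a}(1-N\pp^{-z_i})(1-N\pp^{-z_i'})-1\Big).\]

Let $\zeta_\ww$ be $\zeta_K$ without its Euler factors at $\ww$. Group the variables according to the $j'$ values of the $x_i$, and put
\[\mathcal{Z}=\prod_I\zeta_\ww\Big(1+\sum_{z\in I}z\Big)^{(-1)^{|I|}},\]
where $I$ runs over the non-empty subsets of each group. The ratio of $E_\pp$ to the Euler factor of $\mathcal{Z}$ is $1+O(N\pp^{-2})$ if $\pp\nmid\Delta$, and $1+O(N\pp^{-1})$ in any case. If $C$ is large enough, it follows that
\[\prod_{\pp\nmid\ww}E_\pp=\mathcal{Z}\cdot\big(1+O(\Xi(\Delta)-1+\Xi(\Delta)/w)\big).\]

We always have $\mathcal{Z}\ll L^{O(1)}$, so we may restrict to $|t_i|,|t_i'|\leq\sqrt L$. In that range, $\zeta_\ww(1+z)=(1+o(1))\varrho/(\kappa'z)$. The exponents in each group add up to $-1$. Hence $\mathcal{Z}$ is at most $(\kappa'/L)^{j'}$ times a fixed polynomial in the $|t_i|$, $|t_i'|$. This gives the upper bound.

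If $j'=j$, the integral of $\mathcal{Z}$ factors. The asymptotic formula then follows from
\[\iint\omega^*(t)\omega^*(t')\frac{(1+it)(1+it')}{2+it+it'}\,dt\,dt'=\int_0^\infty\omega'(y)^2dy.\]

\section{Units modulo primes}

We prove Lemma \ref{lem:rom} by the argument of Romanoff \cite{Rom}.

By \eqref{eq:mert}, we may ignore the primes of norm greater than $L/\log L$. The other primes that occur in $\Xi$ do not divide $h$, and they have norm greater than $w$. Expanding the product according to the largest prime involved, we get
\[\Xi(\Delta)-1\ll\sum_{\pp\mid\Delta}\frac{(\log N\pp)^C}{N\pp},\]
where the sum is over these primes.

Let $\ell(\pp)$ be the least length of the exponent vector of a non-torsion $\gamma\in\Gamma$ with $\gamma\equiv1\bmod\pp$. Fix all but one of the variables that occur in a factor of $\Delta$. Then $\pp$ divides that factor only if the remaining variable lies in one residue class. By \S\ref{subs:shifts}(c),
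\[\Prob(\pp\mid\Delta)\ll\frac1{\ell(\pp)}+\frac1{\log Z}.\]
The second term contributes $(\log L)^{O(1)}/\log Z=o(1)$.

There are $B^{O(1)}$ non-torsion elements $\gamma$ with exponent vector of length at most $B$, and each $\gamma-1$ has $O(B)$ prime factors. So only $B^{O(1)}$ primes have $\ell(\pp)\leq B$.

For $c$ small enough, there are thus at most $w^{1/2}$ primes with $\ell(\pp)\leq w^c$. They contribute $O(w^{-1/3})$. The primes with $B<\ell(\pp)\leq2B$ contribute $O((\log B)^{C+1}/B)$. We sum over dyadic $B\geq w^c$ to finish the proof.

\end{document}
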